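\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\U}{\mathrm{U}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
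\DeclareMathOperator{\Hom}{Hom}

\title{Random representations beyond surface groups: Asymptotic regularity and the master field at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Magee proved that a random $\SU(n)$-representation of a surface group of genus at least two is asymptotically regular: the expected normalized trace of every non-trivial element tends to zero. We extend this to a large class of groups that are not surface groups. The class contains the one-relator group with relator $w_0[a,b][c,d]$ for an arbitrary word $w_0$ in other letters, and the one-relator group defined by any sufficiently long product of non-trivial words in disjoint letters. It also contains groups with many relators. For the same presentations, we determine the large-$n$ limit of the associated gauge theory at every coupling. Non-contractible Wilson loops vanish in the limit, and contractible ones are mixed moments of freely independent plaquettes. The results hold for $\SU(n)$, $\SO(n)$ and $\Sp(n)$. The proof does not expand Wilson loops in characters. It twists the representation by a random element of a maximal torus, and analyzes the twist with a loop equation.
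\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Overview and informal statement of the main results}

A family of independent Haar unitary matrices is a random representation of a free group. Voiculescu's theorem \cite{Voi91} says that this representation is \emph{asymptotically regular}: as the dimension grows, the normalized trace of each non-trivial element tends to zero. It is natural to ask what happens when the matrices are conditioned to satisfy relations. Given a finite presentation of a group $\Gamma$, are the relations of $\Gamma$ the only ones seen in the limit?

For the fundamental group of a closed orientable surface of genus at least two, the conditioned law gives the Atiyah--Bott--Goldman measure \cite{Sen03}, and Magee answered the question positively \cite{Mag22,Mag25}. One can also replace the hard constraint by a weight that favors small values of each relator. This gives a lattice gauge theory on the presentation complex, whose large-$n$ limit is called the \emph{master field}. For surfaces and the heat kernel weight, Dahlqvist and Lemoine \cite{DL23,DL25} proposed that the master field is obtained by lifting loops to the universal cover. Dahlqvist \cite{Dah26} proved this for closed orientable surfaces of higher genus.

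These proofs rely on expansions in irreducible characters that are adapted to the surface relation. For an arbitrary presentation, the loop equations do determine the limit when the weight is close to constant \cite{CGM09,Cha19}. That argument is perturbative, and it says nothing about general couplings or about true representations. The problem we address is to go beyond surface groups in these non-perturbative regimes. Our first main result concerns true representations; see Corollary~\ref{cor:flat} for the precise statement.

\begin{thm}[\textsc{informal}]\label{thm:informal1}
Let $w_0$ be any word, and let $R$ be one of
\[
w_0\,[a,b][c,d],\qquad w_0\,a^2b^2c^2d^2,\qquad w_0\,w_1w_2\cdots w_t ,
\]
where distinct factors use disjoint sets of letters. In the last case $w_1,\dots,w_t$ are arbitrary non-trivial words of length at most $\ell$, and $t\geq C\ell^2$ for an absolute constant $C$. Then a random representation of the one-relator group with relator $R$ in $\SU(n)$, $\SO(n)$ or $\Sp(n)$ is asymptotically regular.
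\end{thm}

Our second main result treats all couplings, and allows many relators; see Theorem~\ref{thm:main}.

\begin{thm}[\textsc{informal}]\label{thm:informal2}
Take any finite presentation, and extend each relator by new letters as in Theorem~\ref{thm:informal1}. Give each relator any conjugation invariant weight for which the one-plaquette model has a limiting spectral law. Then all Wilson loops converge in probability. The limit vanishes on non-contractible loops. On contractible loops it is the law of a free family of plaquettes.
\end{thm}

The idea is to cut the group along one element $z$, so that it becomes an amalgamated product. The random representation has an exact symmetry: one side can be conjugated by any element of a maximal torus containing the matrix of $z$. We show that a uniformly random element of this torus makes the two sides free over $z$. Section~\ref{sec:techniques} gives more detail.

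Let us compare this with what was known. When $w_0$ is a product of commutators, the first case of Theorem~\ref{thm:informal1} is a surface group, and we claim no novelty there. Magee's theorem is in fact stronger in that case, since it bounds the expected unnormalized trace. For general words $w_i$, we know of no earlier result of this kind, either for representations or outside the perturbative range of couplings. We do not treat all one-relator groups, and Section~\ref{sec:limits} explains why some hypothesis is necessary.

The paper is organized as follows. Section~\ref{sec:model} defines the measures, and Section~\ref{sec:results} states the results. Section~\ref{sec:algebra} contains the algebraic facts about the limit. Section~\ref{sec:phases} proves the estimate on random phases. Section~\ref{sec:gluing} combines the two and proves the main theorem.

\subsection{Gauge theory on a pinched presentation}\label{sec:model}

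Throughout, $G_n$ runs through one of the three series $\SU(n)$, $\SO(n)$, $\Sp(n)$. We view $G_n$ as a group of $N\times N$ unitary matrices, where $N=n$ in the first two cases and $N=2n$ in the third. Integrals such as $\int dg$ are taken against Haar probability measure. For a matrix $A$, we write $\tr A=\frac1N\Tr A$ and $\|A\|_2=(\tr A^*A)^{1/2}$, and $\|A\|$ is the operator norm. The free group on a finite set $X$ is denoted by $F(X)$.

\begin{defn}
A non-trivial word $u\in F(X)$ is \textbf{well spread} if it is not a proper power and the following holds. For $n$ large and $x$ Haar distributed in $G_n^X$, the matrix $u(x)$ has a density $\rho_u\in L^2(G_n)$, and $\|\rho_u-1\|_{L^2}\to0$ as $n\to\infty$.
\end{defn}

\begin{lem}\label{lem:examples}
There is an absolute constant $C_0$ such that the following words are well spread:
\begin{enumerate}[(i)]
\item $[a,b]$ and $a^2b^2$;
\item $w_1\cdots w_t$, whenever the $w_i$ are non-trivial words of length at most $\ell$ in disjoint sets of letters and $t\geq C_0\ell^2$.
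\end{enumerate}
\end{lem}

For a product of two well spread words, we can condition on \emph{every} value, not only on almost every value.

\begin{lem}\label{lem:fibres}
Let $u\in F(X)$ and $v\in F(Y)$ be well spread, with $X\cap Y=\emptyset$. For $n$ large, there are finite measures $(\fm_g)_{g\in G_n}$ on $G_n^X\times G_n^Y$ with the following properties.
\begin{enumerate}[(i)]
\item The measure $\fm_g$ is carried by $\{u(x)v(y)=g\}$ and is weakly continuous in $g$. Moreover, $\int \fm_g\,dg$ is Haar measure.
\item Both marginals of $\fm_g$ have densities within $\eta_n$ of $1$ in $L^1$, where $\eta_n\to0$ does not depend on $g$.
\item Under $\fm_g$, the conditional law of $y$ given $x$ is invariant under simultaneous conjugation by any element of $G_n$ that commutes with $u(x)^{-1}g$.
\end{enumerate}
\end{lem}

Both lemmas are proved in Section~\ref{sec:fibres}. Property (i) determines the family $(\fm_g)$, since a continuous disintegration is unique.

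\begin{defn}\label{def:pinched}
Let $S,X_1,Y_1,\dots,X_m,Y_m$ be disjoint finite sets, and put
\[
F_j=F(S\cup X_1\cup Y_1\cup\dots\cup X_j\cup Y_j),\qquad 0\leq j\leq m.
\]
A \textbf{pinched presentation} has free group $F=F_m$ and relators
\[
R_j=r_j\,u_j\,v_j,\qquad 1\leq j\leq m,
\]
where $r_j\in F_{j-1}$ is arbitrary, and $u_j\in F(X_j)$ and $v_j\in F(Y_j)$ are well spread. We write $K$ for the normal closure of the relators, and $\Gamma=F/K$.
\end{defn}

We call elements of $F$ \textbf{loops}, elements of $K$ \textbf{contractible} loops, and conjugates of relators \textbf{plaquettes}. Every finitely presented group is a quotient of such a $\Gamma$, because the $r_j$ are arbitrary.

Let $\nu_1,\dots,\nu_m$ be conjugation invariant probability measures on $G_n$, and let $\fm^j$ be the family attached to $(u_j,v_j)$. For $n$ large, define a probability measure on $\Hom(F,G_n)$ by
\begin{equation}\label{eq:measure}
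\int\Phi\,d\PP_n^{\nu}\;\propto\;\int ds\int\nu_1(dc_1)\int\fm^1_{r_1^{-1}c_1}(dx_1,dy_1)\;\cdots\int\nu_m(dc_m)\int \fm^m_{r_m^{-1}c_m}(dx_m,dy_m)\;\Phi .
\end{equation}
Here $s\in G_n^S$, and $r_j$ is evaluated at the matrices that have already been integrated over. There are two cases to keep in mind.

If $\nu_j=h_j(c)\,dc$, then Lemma~\ref{lem:fibres}(i) shows that $\PP^\nu_n$ has density proportional to $\prod_jh_j(R_j)$ with respect to Haar measure. This is the \textbf{lattice gauge theory} on the presentation complex. The usual choices are the Wilson weight $h(c)\propto\exp(\beta N\operatorname{Re}\Tr c)$ and the heat kernel.

If every $\nu_j$ is the point mass at the identity, then $\PP_n^\nu$ is carried by $\Hom(\Gamma,G_n)$. We call it the \textbf{flat measure}. By Lemma~\ref{lem:fibres}(i), $\PP_n^\nu$ depends weakly continuously on $\nu$. Hence the flat measure is the zero-temperature limit of the gauge theory. Equivalently, it is the limit as $\varepsilon\to0$ of Haar measure conditioned on $\|R_j-1\|\leq\varepsilon$ for all $j$.

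\subsection{Main results}\label{sec:results}

A \textbf{trace} on a group is a positive definite, conjugation invariant function equal to $1$ at the identity. We extend traces linearly to the group algebra. The trace $\delta$ equals $1$ at the identity and $0$ elsewhere. Random homomorphisms $\pi_n\colon H\to G_n$ \textbf{converge} to a trace $\tau$ if $\tr\pi_n(h)\to\tau(h)$ in probability for each $h\in H$. A family of subgroups is \textbf{freely independent} under a trace if their group algebras are free in the sense of Voiculescu.

\subsubsection{Main result 1: The master field at every coupling}

\begin{thm}\label{thm:main}
Fix a pinched presentation. For each $j$, let $\nu_{j,n}$ be conjugation invariant probability measures on $G_n$. Assume that there is a probability measure $\mu_j$ on the unit circle such that, for $c$ with law $\nu_{j,n}$,
\[
\tr(c^k)\longrightarrow\int\lambda^k\,d\mu_j(\lambda)\qquad\text{in probability, for all }k\in\ZZ .
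\]
Then the random homomorphisms with law $\PP_n^\nu$ converge to a trace $\phi$ on $F$, which is determined by the following two properties.
\begin{enumerate}[(i)]
\item If $\gamma\notin K$, then $\phi(\gamma)=0$.
\item The group $K$ has a free basis of plaquettes, not depending on the $\mu_j$, whose elements are freely independent under $\phi$. A conjugate of $R_j$ has spectral law $\mu_j$.
\end{enumerate}
\end{thm}

Normalized traces are bounded, so expectations of products of Wilson loops converge too, and they factorize in the limit. By (ii), each $\phi(\gamma)$ is a polynomial in the moments of the $\mu_j$. The hypothesis only involves a one-matrix model, and it puts no restriction on the size of the coupling. For the heat kernel it is verified in \cite{Bia97,Lev17}. For the Wilson weight, $\mu_j$ is the Gross--Witten law \cite{GW80}. The existence of a basis of plaquettes is the Cohen--Lyndon property \cite{CL63}; the point of (ii) is the free independence.

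\subsubsection{Main result 2: Random representations are asymptotically regular}

\begin{cor}\label{cor:flat}
Let $\Gamma$ have a pinched presentation, and let $\pi_n\in\Hom(\Gamma,G_n)$ be sampled from the flat measure. Then
\[
\tr\pi_n(\gamma)\longrightarrow0\quad\text{in probability, for every }\gamma\in\Gamma\setminus\{1\}.
\]
In particular, this holds for the three families in Theorem~\ref{thm:informal1}.
\end{cor}

The first assertion is Theorem~\ref{thm:main}(i). For the second, take $m=1$ and $r_1=w_0$, cut the rest of the relator into two halves, and apply Lemma~\ref{lem:examples}.

\subsection{Proof techniques and inputs from the literature}\label{sec:techniques}

Consider a single relation $u(x)v(y)=h$, where $h$ is built from matrices that are already understood. Put $z=u(x)^{-1}h$, so that the relation reads $v(y)=z$. By Lemma~\ref{lem:fibres}(ii), each of the tuples $x$ and $y$ is nearly Haar distributed on its own. What has to be determined is their relative position.

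We work in an eigenbasis of $z$, and conjugate $y$ by a diagonal matrix of independent uniform phases. This does not change the joint law. It uses only about $N$ random variables, so it cannot produce freeness for arbitrary matrices. It does so when two conditions hold: the diagonals on one side are close to functions of $z$, and all entries on the other side are small. We obtain both by averaging over conjugation by powers of $z$. The effect of the phases is then computed by a loop equation, applied at the first phase of the loop. Every term of this equation contains an entry of a shorter loop, and so it can be solved by induction.

Several of these ideas have a history. For surfaces, the torus symmetry is generated by Goldman's twist flows \cite{Gol86}. Producing freeness with amalgamation by conjugating inside a commutant goes back to Popa; see \cite{Pop14}, and see \cite{BDJ08} for matrix models. Random phases are combined with matrices having small entries in \cite{TCSV10,AF14}, and freeness over the diagonal is obtained from random permutations in \cite{ACDGM21}. Averaging over conjugates is Powers' method \cite{Pow75}.

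We use the following published results.
\begin{enumerate}
\item[(V)] \emph{Asymptotic freeness} \cite{Voi91,Voi98,CS06}. Haar-random elements of $\Hom(F(X),G_n)$ converge to $\delta$. Suppose that two independent sequences of random homomorphisms into $G_n$ converge, and that one of them has a conjugation invariant law. Then the induced homomorphisms of the free product converge to the free product trace.
\item[(S)] \emph{Strong convergence} \cite{CM14}. If $y$ is Haar distributed in $G_n^Y$ and $P\in\CC[F(Y)]$, then $\|P(y)\|$ converges in probability to the norm of $P$ in the regular representation.
\item[(H)] \emph{Haagerup's inequality} \cite{Haa79}. If $f_1,\dots,f_M$ freely generate a free group, then $\sum_k\alpha_kf_k$ has norm at most $2(\sum_k|\alpha_k|^2)^{1/2}$ in the regular representation.
\item[(W)] \emph{Hypercontractivity on the circle} \cite{Wei80}, in its tensorized form. Let $P$ be a polynomial of degree at most $d$ in independent uniform phases and their conjugates. Then $\|P\|_{L^4}\leq3^{d/2}\|P\|_{L^2}$.
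\item[(Z)] \emph{The Witten zeta function} \cite{GLM12}. The sum of $\chi(1)^{-2}$ over the non-trivial irreducible characters of $G_n$ tends to $0$.
\item[(M)] \emph{Mixing of word measures} \cite[Theorem 1.1(2)]{AGKL26}. There is an absolute integer $C_1$ such that, for every non-trivial word $w$ of length $\ell$, the density of the $C_1\ell^2$-th convolution power of the law of $w$ tends to $1$ in $L^\infty(G_n)$.
\end{enumerate}
Results (V) and (S) are usually stated for $\U(n)$, $\mathrm O(n)$ and $\Sp(n)$. To pass to $\SO(n)$, condition on the determinants. To pass to $\SU(n)$, divide a Haar unitary by the principal $n$-th root of its determinant. This gives a Haar element of $\SU(n)$, and moves the matrix by at most $\pi/n$ in norm. Result (M) is needed only for Lemma~\ref{lem:examples}(ii).

\subsection{The need for a hypothesis and future research directions}\label{sec:limits}

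Corollary~\ref{cor:flat} cannot hold for all one-relator groups. Baumslag \cite{Bau69} found a non-abelian one-relator group whose finite quotients are all cyclic. Finitely generated linear groups are residually finite, so every finite-dimensional representation of this group has abelian image.

The number of factors in Theorem~\ref{thm:informal1} must also grow with $\ell$. Take $R=x_1^\ell\cdots x_t^\ell$ with $2\leq t\leq\ell$, and $G_n=\SU(n)$ with $2\ell\mid n$. The matrices in which each $\ell$-th root of unity has multiplicity $n/\ell$ form a conjugacy class of codimension $n^2/\ell-1$. Therefore, for fixed $n$, the event $\|R-1\|\leq\varepsilon$ has probability at least a constant times $\varepsilon^{t(n^2/\ell-1)}$. This is much larger than the Haar measure of an $\varepsilon$-ball, which has order $\varepsilon^{n^2-1}$. So the density of $R$ is unbounded near the identity, and there is no finite flat measure in the sense of Lemma~\ref{lem:fibres}.

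We leave the following questions open.
\begin{enumerate}
\item Can $t\geq C\ell^2$ be replaced by $t\geq C\ell$? This would follow from a linear bound in (M), a question raised in \cite[Remark 1.2]{AGKL26}.
\item Our proof gives no rate. Is $\EE\Tr\pi_n(\gamma)$ bounded for $\gamma\neq1$, as it is for surface groups? Do operator norms converge?
\item What happens for a generic relator, where no splitting over a cyclic subgroup is available?
\end{enumerate}

\section{Free products of traces that are supported on normal subgroups}\label{sec:algebra}

This section contains no random matrices. In Section~\ref{sec:amalgam} we describe the traces that will arise as limits. In Section~\ref{sec:averaging} we prove the averaging estimate that will control diagonal entries.

\subsection{The support of a free product over a cyclic subgroup}\label{sec:amalgam}

Let $\Lambda=\Lambda_1*_C\Lambda_2$, where $C$ is trivial or infinite cyclic. For $i=1,2$, let $K_i$ be a normal subgroup of $\Lambda_i$ with $K_i\cap C=\{1\}$, and let $\tau_i$ be a trace on $\Lambda_i$ that vanishes outside $K_i$. Let $K_\Lambda$ be the normal closure of $K_1\cup K_2$ in $\Lambda$. Then
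\[
\Lambda/K_\Lambda=(\Lambda_1/K_1)*_C(\Lambda_2/K_2).
\]
For $g\in\Lambda_i$, set
\begin{equation}\label{eq:E}
E(g)=\sum_{\gamma\in C}\tau_i(g\gamma^{-1})\,\gamma .
\end{equation}
At most one term is non-zero, and for that term $\gamma\equiv g$ modulo $K_i$. The linear extension of $E$ is a $\CC[C]$-bimodule projection of $\CC[\Lambda_i]$ onto $\CC[C]$, and it preserves $\tau_i$. Note that it depends only on $\tau_i$ and $C$, not on the choice of $K_i$.

An element of $\CC[\Lambda_i]$ is \textbf{centered} if $E$ kills it. A product is \textbf{alternating} if its factors lie alternately in $\CC[\Lambda_1]$ and $\CC[\Lambda_2]$. A trace $\phi$ on $\Lambda$ is the \textbf{free product of $\tau_1$ and $\tau_2$ over $C$} if it extends both and vanishes on alternating products of centered elements. For trivial $C$, this is the usual free product $\tau_1*\tau_2$.

\begin{obs}\label{obs:span}
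Let $g=g_1\cdots g_k$ be an alternating product of group elements. Then
\[
g-\prod_{l=1}^k\bigl(g_l-E(g_l)\bigr)
\]
is a linear combination of group elements congruent to $g$ modulo $K_\Lambda$, each of which lies in $C$ or is an alternating product of fewer than $k$ factors. In particular, $\CC[\Lambda]$ is spanned by $C$ and the alternating products of centered elements.
\end{obs}

Indeed, each term in the expansion of this difference has some $g_l$ replaced by $E(g_l)$. The latter is a multiple of an element of $C$, which can be absorbed into a neighboring factor when $k\geq 2$.

\begin{lem}\label{lem:support}
Let $\phi$ be the free product of $\tau_1$ and $\tau_2$ over $C$.
\begin{enumerate}[(i)]
\item The trace $\phi$ vanishes outside $K_\Lambda$.
\item The group $K_\Lambda$ is the free product of a family of conjugates of $K_1$ and $K_2$. This family does not depend on the traces, and it is freely independent under $\phi$.
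\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from Observation~\ref{obs:span} by induction on $k$, since $\phi$ vanishes on $C\setminus\{1\}$.

For (ii), let $T$ be the Bass--Serre tree of $\Lambda$, with vertices $g\Lambda_i$ and edges $gC$. The quotient $K_\Lambda\backslash T$ is the Bass--Serre tree of $\Lambda/K_\Lambda$. Choose a subtree $T_0\subset T$ that maps isomorphically onto this quotient. In $K_\Lambda$, edge stabilizers are trivial, and the stabilizer of a vertex $q=g\Lambda_i$ is $K_q=gK_ig^{-1}$. Hence $K_\Lambda$ is the free product of the groups $K_q$ over the vertices $q$ of $T_0$; see \cite[Chapter I, \S\S3--4]{Ser80}.

It remains to check free independence. Let $k\geq2$, and let $q_1,\dots,q_k$ be vertices of $T_0$ with $q_l\neq q_{l+1}$. Let $a_l\in\CC[K_{q_l}]$ satisfy $\phi(a_l)=0$. We must show that $\phi(a_1\cdots a_k)=0$.

Walk in $T_0$ along geodesics from $q_1$ to $q_2$, and so on to $q_k$, and then back to $q_1$. Let $e_1,\dots,e_L$ be the edges crossed, indexed modulo $L$. Write $e_s=t_sC$, using the same representative each time the same edge occurs. Between $e_s$ and $e_{s+1}$ the walk visits a vertex. For $s<L$, put $b_s=a_l$ if this is the scheduled visit to $q_l$, and $b_s=1$ otherwise. Put $b_L=a_1$ if $q_k\neq q_1$, and $b_L=a_ka_1$ if $q_k=q_1$. Since $\phi$ is a trace,
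\[
\phi(a_1\cdots a_k)=\phi(d_1\cdots d_L),\qquad d_s=(t_s^{-1}b_st_s)(t_s^{-1}t_{s+1}).
\]
If the vertex visited is a coset of $\Lambda_i$, then $t_s^{-1}b_st_s\in\CC[K_i]$ and $t_s^{-1}t_{s+1}\in\Lambda_i$. So the product $d_1\cdots d_L$ is alternating. We claim that $d_s$ is centered for $s<L$.

\medskip
\noindent\underline{\emph{Case 1:}} $e_s\neq e_{s+1}$. These edges have distinct images in $K_\Lambda\backslash T$. Thus $t_s^{-1}t_{s+1}\notin K_iC$, and $E(d_s)=0$ by \eqref{eq:E}.

\medskip
\noindent\underline{\emph{Case 2:}} $e_s=e_{s+1}$. The walk turns back, so this is a scheduled visit and $b_s=a_l$ for some $l$. Then $d_s\in\CC[K_i]$, and $E(d_s)=\phi(a_l)\cdot1=0$.

\medskip
Finally, write $d_L=(d_L-E(d_L))+E(d_L)$. The element $d_{L-1}E(d_L)$ is centered, so both resulting terms are alternating products of centered elements. Hence $\phi(d_1\cdots d_L)=0$.
\end{proof}

\subsection{Averaging along the amalgamated element}\label{sec:averaging}

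Let $H$ be a group with an arbitrary trace $\tau_H$, and let $h\in H$. Let $u\in F(X)$ be non-trivial and not a proper power. Put
\[
\Lambda_1=H*F(X),\qquad\tau=\tau_H*\delta,\qquad z=u^{-1}h,\qquad C=\langle z\rangle .
\]
Let $p\colon\Lambda_1\to F(X)$ be the projection that kills $H$. By Lemma~\ref{lem:support}(i), applied with trivial amalgamated subgroup, $\tau$ vanishes outside $\ker p$. Since $p(z)=u^{-1}$ has infinite order, $C$ is infinite cyclic and meets $\ker p$ trivially. So \eqref{eq:E} defines $E$ on $\CC[\Lambda_1]$. We write $\|a\|_\tau=\tau(a^*a)^{1/2}$.

\begin{lem}\label{lem:average}
For every $g\in\Lambda_1$, as $M\to\infty$,
\[
\Bigl\|\frac1M\sum_{k=1}^Mz^k\bigl(g-E(g)\bigr)z^{-k}\Bigr\|_\tau\longrightarrow0
\qquad\text{and}\qquad
\Bigl\|\frac1M\sum_{k=1}^Mz^kgz^{k}\Bigr\|_\tau\longrightarrow0 .
\]
\end{lem}

\begin{proof}
Put $t=u^{-1}$. Group elements with distinct images under $p$ are orthonormal. No non-trivial element of a free group is conjugate to its inverse, so the elements $t^kp(g)t^k$ are distinct. This proves the second limit. For the first we consider two cases.

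\medskip
\noindent\underline{\emph{Case 1:}} $p(g)\notin\langle t\rangle$. Then $E(g)=0$. Since $t$ is not a proper power, the centralizer of every non-trivial power of $t$ is $\langle t\rangle$. So the elements $t^kp(g)t^{-k}$ are distinct, and the norm equals $M^{-1/2}$.

\medskip
\noindent\underline{\emph{Case 2:}} $p(g)\in\langle t\rangle$. After multiplying $g$ by a power of $z$, we may assume that $g\in\ker p$, so that $E(g)=\tau(g)\cdot1$. It suffices to prove that
\begin{equation}\label{eq:factor}
\tau(g^{-1}z^kgz^{-k})=|\tau(g)|^2\qquad\text{for all large }k .
\end{equation}
Indeed, each term of the average is then orthogonal to all but a bounded number of the others.

The group $\ker p$ is generated by the subgroups $fHf^{-1}$, $f\in F(X)$. These are freely independent under $\tau$, because $f^{-1}f'$ has trace zero for $f\neq f'$. For $A\subset F(X)$, let $H_A$ be the group generated by the $fHf^{-1}$ with $f\in A$. Choose a finite set $A$ with $g\in H_A$, and choose $i_0\geq1$ such that $t^i\notin A$ for $i>i_0$. With $h_i=t^iht^{-i}$, we have $z^k=h_1\cdots h_k\,t^k$. For $k>i_0$, put $P=h_1\cdots h_{i_0}$ and $Q=h_{i_0+1}\cdots h_k$. Then
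\[
\tau(g^{-1}z^kgz^{-k})=\tau\bigl((P^{-1}g^{-1}P)\,(Q\,t^kgt^{-k}Q^{-1})\bigr).
\]
The two factors lie in $H_{A'}$ and $H_{A''}$, where
\[
A'=A\cup\{t,\dots,t^{i_0}\},\qquad A''=t^kA\cup\{t^{i_0+1},\dots,t^k\}.
\]
For large $k$ these sets are disjoint. The trace then factorizes, which gives \eqref{eq:factor}.
\end{proof}

\section{Conjugation by random phases and a loop equation}\label{sec:phases}

Partition the indices $\{1,\dots,N\}$ into \textbf{classes} of size one or two. Attach to the classes $\alpha$ independent uniform phases $\zeta_\alpha$. Let $D$ be a diagonal matrix with $D_{kk}=\zeta_\alpha^{\pm1}$ for $k\in\alpha$, where the signs are fixed.

A matrix is \textbf{hollow} if its $(k,k')$ entry vanishes whenever $k$ and $k'$ lie in the same class. It is \textbf{$\varepsilon$-flat} if all its entries have modulus at most $\varepsilon$.

\begin{defn}\label{def:admissible}
Consider a product
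\begin{equation}\label{eq:product}
W=M_0D^{e_1}M_1D^{e_2}\cdots D^{e_r}M_r,\qquad e_s\in\{\pm1\},
\end{equation}
where the $M_s$ are deterministic and $\|M_s\|\leq1$. We call $r$ its \textbf{length}. For $r\geq1$, the product is \textbf{$\varepsilon$-admissible} if $M_1,\dots,M_{r-1}$ are hollow and at least one of any two consecutive matrices $M_{s-1},M_s$ is $\varepsilon$-flat. For $r=0$, it is $\varepsilon$-admissible if $M_0$ is $\varepsilon$-flat.
\end{defn}

A consecutive subproduct of an admissible product is again admissible, provided that it has length at least one.

\begin{prop}\label{prop:phases}
For each $r$ there is a constant $B_r$, independent of $N$, such that every $\varepsilon$-admissible product $W$ of length $r$ satisfies
\[
\max_{i,j}\|W_{ij}\|_{L^2}\leq B_r\,\varepsilon .
\]
In particular, $\EE|\tr W|^2\leq B_r^2\varepsilon^2$.
\end{prop}

\begin{proof}
Let $\theta_r$ be the supremum of $\|W_{ij}\|_{L^2}$ over all $i,j$ and all $\varepsilon$-admissible products of length at most $r$. Then $\theta_0\leq\varepsilon$. Fix an admissible $W$ of length $r\geq1$. We bound the variance and the mean of $W_{ij}$ in terms of $\theta_{r-1}$.

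Let $\partial_\alpha=\zeta_\alpha\,\partial/\partial\zeta_\alpha$. It multiplies a Laurent monomial by its exponent of $\zeta_\alpha$. So for every Laurent polynomial $P$,
\begin{equation}\label{eq:calculus}
\EE[\partial_\alpha P]=0\qquad\text{and}\qquad\Var(P)\leq\sum_\alpha\EE|\partial_\alpha P|^2 .
\end{equation}
For $1\leq s\leq r$, write $W=L^sD^{e_s}R^s$ by cutting \eqref{eq:product} at the $s$-th phase. The rows of $L^s$ and the columns of $R^s$ have Euclidean norm at most one.

\medskip
\noindent\underline{\emph{The variance.}} By the Leibniz rule,
\[
|\partial_\alpha W_{ij}|\leq\sum_{s=1}^r\sum_{k\in\alpha}|L^s_{ik}|\,|R^s_{kj}| .
\]
For each $s$, at least one of $L^s$ and $R^s$ is admissible of length less than $r$. If $r\geq2$, this is because one of them has positive length. If $r=1$, it is because one of $M_0,M_1$ is flat. By Cauchy--Schwarz and (W),
\[
\sum_k\EE|L^s_{ik}R^s_{kj}|^2\leq\sum_k\|L^s_{ik}\|_{L^4}^2\|R^s_{kj}\|_{L^4}^2\leq3^r\sum_k\|L^s_{ik}\|_{L^2}^2\|R^s_{kj}\|_{L^2}^2\leq3^r\theta_{r-1}^2 .
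\]
In the last step we bounded the admissible factor by $\theta_{r-1}$ and summed the other over $k$. Now \eqref{eq:calculus} gives
\begin{equation}\label{eq:var}
\Var(W_{ij})\leq2r^23^r\theta_{r-1}^2 .
\end{equation}

\medskip
\noindent\underline{\emph{The mean.}} We have
\[
\EE W_{ij}=\sum_k(M_0)_{ik}\,\EE\bigl[D_{kk}^{e_1}R^1_{kj}\bigr].
\]
Fix $k$, and let $\alpha$ be its class. For $2\leq s\leq r$, put $V^s=M_1D^{e_2}\cdots M_{s-1}$, so that $R^1=V^sD^{e_s}R^s$. Apply the first identity in \eqref{eq:calculus} to $P=D^{e_1}_{kk}R^1_{kj}$. This gives the loop equation at the first phase:
\begin{equation}\label{eq:loop}
\EE\bigl[D_{kk}^{e_1}R^1_{kj}\bigr]=\sum_{s=2}^r\sum_{k'\in\alpha}\pm\,\EE\bigl[D_{kk}^{e_1}\,V^s_{kk'}\,D_{k'k'}^{e_s}\,R^s_{k'j}\bigr].
\end{equation}
If $r=1$, the sum is empty. If $r\geq2$, the term $s=2$ vanishes, because $V^2=M_1$ is hollow. For $s\geq3$, the product $V^s$ is admissible of length less than $r$. Therefore, by Cauchy--Schwarz,
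\begin{equation}\label{eq:mean}
|\EE W_{ij}|\leq\theta_{r-1}\sum_{s=3}^r\sum_\alpha\sum_{k,k'\in\alpha}|(M_0)_{ik}|\,\|R^s_{k'j}\|_{L^2}\leq2r\,\theta_{r-1}.
\end{equation}

Together, \eqref{eq:var} and \eqref{eq:mean} give $\theta_r\leq4r\,3^{r/2}\theta_{r-1}$. The proposition follows by induction.
\end{proof}

\section{Gluing relators and convergence to the master field}\label{sec:gluing}

In Section~\ref{sec:fibres} we prove the two lemmas from the introduction. Section~\ref{sec:one} shows how to attach one relator, and Section~\ref{sec:proof} iterates this to prove Theorem~\ref{thm:main}.

\subsection{Well spread words and their fibre measures}\label{sec:fibres}

\begin{proof}[Proof of Lemma~\ref{lem:examples}]
The word $[a,b]$ is not a proper power. Neither is a product of at least two non-trivial words in disjoint letters, by the normal form in free products.

For a word $w$ and an irreducible character $\chi$, put $\widehat w(\chi)=\EE\chi(w)/\chi(1)$. These coefficients have modulus at most one, and they multiply when words in disjoint letters are concatenated. By Plancherel's theorem,
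\[
\|\rho_w-1\|_{L^2}^2=\sum_{\chi\neq1}\chi(1)^2|\widehat w(\chi)|^2,
\]
and a density in $L^2$ exists exactly when the sum is finite. By the formulas of Frobenius and Frobenius--Schur, $|\widehat w(\chi)|\leq\chi(1)^{-2}$ for $w=[a,b]$ and for $w=a^2b^2$. So (i) follows from (Z).

For (ii), take $C_0=\max(C_1,2)$. H\"older's inequality gives
\[
\sum_{\chi\neq1}\chi(1)^2\prod_{i=1}^t|\widehat{w_i}(\chi)|^2\leq\prod_{i=1}^t\Bigl(\sum_{\chi\neq1}\chi(1)^2|\widehat{w_i}(\chi)|^{2t}\Bigr)^{1/t}.
\]
Since $t\geq C_1\ell^2$, each sum on the right tends to zero by (M).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fibres}]
Let $\kappa(dy\mid b)$ be a regular conditional law of a Haar tuple $y$ given $v(y)=b$. Haar measure is conjugation invariant and $v$ is equivariant. So, after averaging over $G_n$, we may assume that $\kappa(\,\cdot\mid kbk^{-1})$ is the image of $\kappa(\,\cdot\mid b)$ under conjugation by $k$, for all $k$ and $b$. Define
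\[
\fm_g(dx,dy)=\rho_v\bigl(u(x)^{-1}g\bigr)\,dx\;\kappa\bigl(dy\mid u(x)^{-1}g\bigr).
\]
The matrix $u(x)$ has a density. Hence, for every $g$, this definition is unaffected by changes of $\rho_v$ or $\kappa$ on null sets, and $\fm_g$ is carried by $\{uv=g\}$. Property (iii) is immediate. The substitution $b=u(x)^{-1}g$ shows that $\int\fm_g\,dg$ is Haar measure.

For continuous functions $\Phi_1(x)$ and $\Phi_2(y)$, we have $\int\Phi_1\Phi_2\,d\fm_g=(f_1*f_2)(g)$, where
\[
f_1=\rho_u\,\EE[\Phi_1\mid u=\cdot\,],\qquad f_2=\rho_v\,\EE[\Phi_2\mid v=\cdot\,].
\]
Both functions are in $L^2$, so their convolution is continuous. By the Stone--Weierstrass theorem, $g\mapsto\fm_g$ is weakly continuous. This proves (i).

The same formula shows that the marginals of $\fm_g$ have densities $\rho_v(u(x)^{-1}g)$ and $\rho_u(g\,v(y)^{-1})$. For the first,
\[
\int\bigl|\rho_v(u(x)^{-1}g)-1\bigr|\,dx=\int\rho_u(a)\,\bigl|\rho_v(a^{-1}g)-1\bigr|\,da\leq\|\rho_u\|_{L^2}\|\rho_v-1\|_{L^2}.
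\]
The second is symmetric, and (ii) follows.
\end{proof}

In particular, the total mass of $\fm_g$ tends to $1$ uniformly in $g$. We write $\overline{\fm}_g$ for the normalized measure. Its marginals tend to Haar measure in total variation, again uniformly in $g$.

\subsection{Attaching one relator}\label{sec:one}

\begin{prop}\label{prop:gluing}
Let $H$ be a countable group, let $h\in H$, and let $\pi_n\colon H\to G_n$ be random homomorphisms converging to a trace $\tau_H$. Let $u\in F(X)$ and $v\in F(Y)$ be well spread. Given $\pi_n$, sample $(x,y)$ from $\overline{\fm}_{\pi_n(h)}$. These data extend $\pi_n$ to the group
\[
\Lambda=\Lambda_1*_C\Lambda_2,\qquad\Lambda_1=H*F(X),\qquad\Lambda_2=F(Y),
\]
where $C$ identifies $z=u^{-1}h$ with $v$. The extensions converge to the free product of $\tau_H*\delta$ and $\delta$ over $C$.
\end{prop}

\begin{proof}
We keep the name $\pi_n$ for the extension, and put $Z=\pi_n(z)=v(y)$. All limits below are in probability.

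\medskip
\noindent\underline{\emph{Step 1: Each side on its own.}} The pair $(\pi_n|_H,x)$ is within $o(1)$ in total variation of the pair in which $x$ is Haar distributed and independent of $\pi_n|_H$. By (V), the restriction $\pi_n|_{\Lambda_1}$ converges to $\tau=\tau_H*\delta$. Similarly, $y$ is within $o(1)$ of a Haar tuple. So $\pi_n|_{\Lambda_2}$ converges to $\delta$, and the conclusion of (S) holds for $y$.

\medskip
\noindent\underline{\emph{Step 2: The twist.}} Choose, measurably in $Z$, a maximal torus of $G_n$ that contains $Z$ and an orthonormal basis of $\CC^N$ that diagonalizes this torus. From now on, all matrices are written in this basis.

For $\SO(n)$ and $\Sp(n)$, let $D$ be a uniform element of the torus. Its diagonal entries come in pairs $\zeta_\alpha,\zeta_\alpha^{-1}$, which define classes of size two. For $\SO(n)$ with $n$ odd, there is also one spare index, where the entry is $1$. For $\SU(n)$, let $D$ be a diagonal matrix of independent uniform phases, with classes of size one. Conjugation by $D$ then agrees with conjugation by an element of the torus. In all cases the phases are independent of $\pi_n$. By Lemma~\ref{lem:fibres}(iii),
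\begin{equation}\label{eq:twist}
\bigl(\pi_n|_{\Lambda_1},\,y\bigr)\quad\text{and}\quad\bigl(\pi_n|_{\Lambda_1},\,DyD^{-1}\bigr)\quad\text{have the same law.}
\end{equation}

\medskip
\noindent\underline{\emph{Step 3: Centered elements of the first side are nearly hollow.}} For a matrix $A$, let $A^{\mathrm d}$ be its diagonal part. Let $A^{\mathrm a}$ keep only the entries $(k,k')$ with $k\neq k'$ in the same class. Both operations are contractions for $\|\cdot\|_2$. Put $\Delta(A)=A^{\mathrm d}+A^{\mathrm a}$. This is a block diagonal compression of $A$, so $\|\Delta(A)\|\leq\|A\|$, and $A-\Delta(A)$ is hollow. The two entries of $Z$ in a class of size two are inverse to each other. Therefore, for every integer $l$,
\[
(Z^lAZ^{-l})^{\mathrm d}=A^{\mathrm d}\qquad\text{and}\qquad(Z^lAZ^{l})^{\mathrm a}=A^{\mathrm a}.
\]
Fix $g\in\Lambda_1$ and let $A=\pi_n(g-E(g))$. Since $\pi_n(E(g))$ is diagonal, $A^{\mathrm a}=\pi_n(g)^{\mathrm a}$. So for each $M$,
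\[
\|\Delta(A)\|_2\leq\Bigl\|\pi_n\Bigl(\frac1M\sum_{l=1}^Mz^l\bigl(g-E(g)\bigr)z^{-l}\Bigr)\Bigr\|_2+\Bigl\|\pi_n\Bigl(\frac1M\sum_{l=1}^Mz^lgz^l\Bigr)\Bigr\|_2 .
\]
By Step 1, the two terms converge to the norms in Lemma~\ref{lem:average}. Letting $M\to\infty$ gives
\begin{equation}\label{eq:hollow}
\bigl\|\Delta\bigl(\pi_n(g-E(g))\bigr)\bigr\|_2\longrightarrow0 .
\end{equation}

\medskip
\noindent\underline{\emph{Step 4: Centered elements of the second side are flat.}} Fix $f\in F(Y)\setminus\langle v\rangle$ and let $B=\pi_n(f)$. Conjugation by $Z$ multiplies $B_{ij}$ by $Z_{ii}/Z_{jj}$. Choosing $\omega=Z_{jj}/Z_{ii}$ shows that
\begin{equation}\label{eq:powers}
\max_{i,j}|B_{ij}|\leq\sup_{|\omega|=1}\Bigl\|\pi_n\Bigl(\frac1M\sum_{l=1}^M\omega^l\,v^lfv^{-l}\Bigr)\Bigr\| .
\end{equation}
Since $v$ is not a proper power, it does not commute with $f$. So $v$ and $f$ freely generate a free group, and hence so do the conjugates $v^lfv^{-l}$. By (S) and (H), for each fixed $\omega$ the norm in \eqref{eq:powers} converges to a number at most $2/\sqrt M$. The norm is an $M$-Lipschitz function of $\omega$, so the convergence is uniform in $\omega$. Letting $M\to\infty$ gives
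\begin{equation}\label{eq:flat}
\max_{i,j}|\pi_n(f)_{ij}|\longrightarrow0 .
\end{equation}
In particular, $\|\Delta(\pi_n(f))\|_2\to0$.

\medskip
\noindent\underline{\emph{Step 5: Alternating products.}} The centered elements of $\CC[\Lambda_1]$ are spanned by the $g-E(g)$. Those of $\CC[\Lambda_2]$ are spanned by the $f\notin\langle v\rangle$. Let $a$ be an alternating product of such elements. We claim that $\tr\pi_n(a)\to0$. If $a$ has a single factor, this follows from Step 1.

Otherwise, by \eqref{eq:twist}, we may replace each factor $\pi_n(f)$ by $D\pi_n(f)D^{-1}$. After inserting an identity matrix at either end if needed, the product has the form \eqref{eq:product}. Its matrices $M_s$ have norm at most $2$ and do not depend on the phases. Of any two consecutive ones, one is of the form $\pi_n(f)$.

Replace each $M_s$, other than the inserted identities, by $M_s-\Delta(M_s)$. All the matrices involved are bounded in operator norm. So by \eqref{eq:hollow} and \eqref{eq:flat}, this changes the normalized trace by $o(1)$. If there is a spare index, delete its row and column from every matrix. This changes the product by a matrix of bounded rank and bounded norm, and so changes the normalized trace by $O(1/N)$.

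After dividing each matrix by $4$, we have an $\varepsilon_n$-admissible product. Here $\varepsilon_n$ depends only on $\pi_n$, and $\varepsilon_n\to0$ by \eqref{eq:flat}. Proposition~\ref{prop:phases}, applied conditionally on $\pi_n$, proves the claim.

\medskip
Finally, by Observation~\ref{obs:span}, the claim and Step 1 show that $\tr\pi_n(g)$ converges to a constant $\phi(g)$ for every $g\in\Lambda$. As a pointwise limit of traces, $\phi$ is a trace. It extends $\tau$ and $\delta$, and it vanishes on alternating products of centered elements. So it is their free product over $C$.
\end{proof}

\subsection{The master field of a pinched presentation}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\QQ_n$ be defined as in \eqref{eq:measure}, with each $\fm^j$ replaced by its normalization $\overline{\fm}{}^j$. The density of $\PP_n^\nu$ with respect to $\QQ_n$ is proportional to a product of $m$ total masses, and each of these tends to $1$ uniformly. So it is enough to prove the theorem for $\QQ_n$. Under $\QQ_n$ the matrices are sampled in order. First $s$ is Haar distributed. Then, for each $j$, we sample an independent $c_j$ from $\nu_{j,n}$, and we sample $(x_j,y_j)$ from $\overline{\fm}{}^j_{r_j^{-1}c_j}$.

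Let $K^{(j)}$ be the normal closure of $R_1,\dots,R_j$ in $F_j$. We prove by induction on $j$ that the restrictions to $F_j$ converge to a trace $\phi_j$, and that $\phi_j$ satisfies (i) and (ii) with $K^{(j)}$ in place of $K$. For $j=0$, this is (V), with $\phi_0=\delta$.

Suppose that the statement holds for $j-1$. Let $H=F_{j-1}*\langle c\rangle$, where the new letter $c$ is sent to $c_j$. Let $\sigma_j$ be the trace on $\langle c\rangle$ given by the moments of $\mu_j$. By (V), the homomorphisms of $H$ converge to $\tau_H=\phi_{j-1}*\sigma_j$. Apply Proposition~\ref{prop:gluing} with $h=r_j^{-1}c$, $u=u_j$ and $v=v_j$. The amalgamating relation $u_j^{-1}r_j^{-1}c=v_j$ says exactly that $c=R_j$. It eliminates $c$, so $\Lambda=F_j$. Thus the restrictions to $F_j$ converge to a trace $\phi_j$.

This trace is built from $\phi_{j-1}$ in three steps, and we apply Lemma~\ref{lem:support} to each.
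\begin{enumerate}
\item For $H=F_{j-1}*\langle c\rangle$, use the normal subgroups $K^{(j-1)}$ and $\langle c\rangle$. Call their normal closure $K'$.
\item For $\Lambda_1=H*F(X_j)$, use $K'$ and the trivial subgroup. Call their normal closure $K''$.
\item For $F_j=\Lambda_1*_CF(Y_j)$, use $K''$ and the trivial subgroup. This is allowed because $K''$ lies in the kernel of the projection to $F(X_j)$, and so meets $C$ trivially.
\end{enumerate}
The normal closure obtained in the last step is $K^{(j)}$. Lemma~\ref{lem:support}(i) shows that $\phi_j$ vanishes outside it. By Lemma~\ref{lem:support}(ii) and the associativity of freeness, $K^{(j)}$ is a free product of conjugates of $K^{(j-1)}$ and $\langle R_j\rangle$, and these are freely independent under $\phi_j$. By the induction hypothesis, each conjugate of $K^{(j-1)}$ has a free basis of freely independent plaquettes. Together with the conjugates of $R_j$, these form the required basis of $K^{(j)}$. Plaquettes have the stated laws, since $\phi_j$ is conjugation invariant and extends $\phi_{j-1}$ and $\sigma_j$.

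This completes the induction, and the case $j=m$ is the theorem.
\end{proof}

\end{document}
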